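\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\Sn}{\mathfrak{S}_n}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\numberwithin{equation}{section}

\title{\bf $\boldsymbol{C_2}$-cofiniteness without finite closure under fusion for a family of $\boldsymbol{\W}$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We disprove the conjecture of Carqueville and Flohr that $C_2$-cofiniteness is equivalent to rationality in the sense of Gaberdiel and Kausch. The higher rank triplet algebras $\W(p)_{A_r}$ with $p\geq r\geq 2$ are $C_2$-cofinite, yet each has an irreducible module that generates infinitely many indecomposable modules under fusion. The other implication holds for all simple $\W$-algebras.
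\end{abstract}

\section{Introduction}

Fusion records which representations of a chiral algebra occur in the operator product of two fields. In a rational conformal field theory it is described by a finite table. In a logarithmic theory, the product of two irreducible modules may contain modules that are reducible but indecomposable. These have to be fused in turn, and it is not evident that the process ever stops.

Gaberdiel and Kausch \cite{gk} discovered that it does stop for the triplet algebra at $c=-2$, and for this reason they called that theory rational. Let us say that a vertex operator algebra has \textit{finite closure} if there is a finite set of indecomposable modules which contains all irreducible $\N$-gradable modules, and such that the fusion product of any two members is a direct sum of members. (The irreducible modules have to be included, since the vacuum module alone always closes.)

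Carqueville and Flohr \cite{cf} studied Zhu's $C_2$-cofiniteness condition \cite{zhu} for all triplet algebras $\W(p)$, and they conjectured that this condition is equivalent to rationality in the sense of \cite{gk}. The finiteness of the fusion table could then be read off from the algebra itself. The triplet algebras are indeed $C_2$-cofinite \cite{cf}, \cite{am08}, and their irreducible and projective modules close under fusion \cite{tw}.

\vspace{0.2cm}

Three general theorems bear on the conjecture, and we will use all of them. By a $\W$-algebra we mean a finitely strongly generated vertex operator algebra of CFT type, i.e.\ with $V=\coprod_{m\in\N}V_{(m)}$ and $V_{(0)}=\C\mathbf 1$.
\begin{enumerate}
\item[(i)] If $V$ is $C_2$-cofinite and of CFT type, its grading-restricted generalized modules form a finite abelian category with an associative and braided fusion product $\boxtimes$ (Huang \cite{hu}, building on \cite{hlz}).
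\item[(ii)] If $V$ is also simple and self-contragredient, this category is rigid, and duals are contragredient modules (McRae \cite{mc}).
\item[(iii)] A simple $\W$-algebra is $C_2$-cofinite if and only if its Zhu algebra $A(V)$ is finite-dimensional (Dong, Gao, Ren and Zhu \cite{dgrz}).
\end{enumerate}

In this paper we decide the conjecture. For simple $\W$-algebras, finite closure implies $C_2$-cofiniteness; this follows quickly from (iii). Our main result is that the converse is false, even under all hypotheses of (ii). It fails for the closest relatives of the triplet algebras, the algebras $\W(p)_{A_r}$ of Feigin and Tipunin \cite{ft}, whenever $p\geq r\geq2$. Within this family, finite closure is thus special to rank one. The $C_2$-cofiniteness of these algebras was conjectured in \cite{am12}. We need it and know of no published proof, so one is included.

The argument compares two structures. On the one hand, $SL_{r+1}$ acts on the algebra, and this forces the copies of each indecomposable module in a fusion power to be arranged symmetrically under the Weyl group. On the other hand, omitting one screening operator gives an extension which is essentially the algebra of rank $r-1$. For $r=2$, fusion powers can be computed in this extension, and their nonprojective part drifts in a fixed direction. A finite list of summands cannot account for both facts.

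Induction to free field extensions is a central tool of Creutzig, Lentner and Rupert \cite{clr}. The example is suggested by the conjectured correspondence with small quantum groups \cite{ft} and by Ostrik's cells of tilting modules \cite{os}, but the proof uses neither. We do not settle the older question, also recalled in \cite{cf}, of whether complete reducibility implies $C_2$-cofiniteness when finite strong generation is not assumed.

\vspace{0.2cm}

Section 2 collects the tools and describes the algebras. In section 3 we treat the true implication and the $C_2$-cofiniteness of $\W(p)_{A_r}$. We then disprove finite closure, first in rank two and afterwards in general.

\section{Preliminaries}

\subsection*{The subspaces $\boldsymbol{C_1}$ and $\boldsymbol{C_2}$}

Modes are defined by $Y(a,x)=\sum_k a_kx^{-k-1}$. For a module $X$, let $C_1(X)$ be the span of all $a_{-1}u$ with $u\in X$ and $a$ of positive weight, and put $\rk X=\dim X/C_1(X)$. Suppose that $X_1,X_2,X_3$ are grading-restricted and that $X_3$ is spanned by the coefficients of a logarithmic intertwining operator on $X_1\otimes X_2$. Then Nahm's inequality
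\be\label{nahm}
\rk X_3\leq \rk X_1\cdot\rk X_2
\ee
holds \cite{na}, \cite{mi14}, \cite{ms}. The reason is that the matrix elements with a functional on $X_3/C_1(X_3)$ are determined by a solution of a first order linear system of size $\rk X_1\cdot\rk X_2$.

The commutative algebra $R(V)=V/C_2(V)$ maps onto $\gr A(V)$. It is finitely generated exactly when $V$ is finitely strongly generated. Li's decreasing filtration \cite{li05} satisfies
\be\label{li}
F^mV=V\quad(m\leq0),\qquad F^1V=C_2(V),\qquad a_kF^mV\subset F^{m-k-1}V\quad(k\in\Z).
\ee

\subsection*{Finite tensor categories}

Let $\cC$ be a finite braided tensor category \cite{egno}; rigidity is part of this term. The Frobenius--Perron dimension $d(X)$ is the exponential growth rate of the length of $X^{\otimes k}$. It is additive on exact sequences, multiplicative, at least $1$ for $X\neq0$, and preserved by exact tensor functors. We will use the following bound:
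\be\label{growth}
\text{if }\ \dim\Hom(X^{\otimes k},\mathbf 1)\leq n^k\ \text{ for all }k,\ \text{ then }\ d(X)\leq n.
\ee

To prove it, let $\cD$ be the category of subquotients of finite sums of tensor powers of $X$. For simple $S\in\cD$, let $P_S$ be its projective cover in $\cD$. If $Z\in\cD$, the largest quotient of $Z^*\otimes P_S$ that lies in $\cD$ represents the exact functor $\Hom(P_S,Z\otimes\,\cdot\,)$. It is therefore $\bigoplus_TP_T^{\oplus[Z\otimes T:S]}$. Now
\[
\sum_Sd(S)\sum_T[Z\otimes T:S]\,d(P_T)=d(Z)\sum_Td(T)d(P_T)=\sum_Sd(S)\,d(Z^*\otimes P_S),
\]
so this quotient is all of $Z^*\otimes P_S$. Taking $S=\mathbf 1$ gives $Z^*\in\cD$. Thus $\cD$ is a finite tensor category, and $P_S$ is also injective. Hence $P_S$ is a direct summand of some $X^{\otimes k_S}$, and
\[
[(X^{\otimes k})^*:S]=\dim\Hom(P_S\otimes X^{\otimes k},\mathbf 1)\leq n^{k+k_S}.
\]
Multiplying by $d(S)$ and summing gives $d(X)^k\leq\text{const}\cdot n^k$, which proves (\ref{growth}).

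Next let $\cC$ be the module category of an algebra $V$ as in (ii), and let $B\supset V$ be a simple vertex operator algebra with the same conformal vector. Then $B$ is a simple commutative algebra in $\cC$ \cite{hkl}. Its module objects form a finite tensor category $\cC_B$ \cite{cst}, \cite{cmsy}. Induction
\[
F:\cC\to\cC_B,\qquad F(X)=B\boxtimes X,
\]
is an exact tensor functor, left adjoint to restriction. The $B$-modules in the usual sense are the local objects of $\cC_B$, and on them the tensor product is the fusion product over $B$ \cite{ckm}.

\subsection*{Higher rank triplet algebras}

Fix integers $r\geq1$ and $p\geq\max(r,2)$, and put $n=r+1$. Let $Q\subset P$ be the root and weight lattices of $\mathfrak{sl}_n$ in $\h^*=\{\gamma\in\C^n\,|\,\sum_i\gamma_i=0\}$. We write $\alpha_i$ for the simple roots, $\varpi_i$ for the fundamental weights, $\rho$ for the sum of the $\varpi_i$, and $P_+$ for the dominant weights. The Weyl group is $\Sn$. The irreducible representation of highest weight $\lambda$ is $L(\lambda)$, and $\varepsilon_1=\varpi_1,\varepsilon_2,\ldots,\varepsilon_n$ are the weights of $L(\varpi_1)$.

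Let $\pi_\mu$ be the Fock module of momentum $\mu/\sqrt p$, with generating vector $e^\mu$. The conformal vector is chosen so that $e^\mu$ has weight
\be\label{weight}
h(\gamma)=\frac{(\gamma,\gamma)-(p-1)^2(\rho,\rho)}{2p},\qquad\gamma=\mu-(p-1)\rho.
\ee
The zero modes of $e^{-\alpha_i}$ and $e^{p\alpha_i}$ are the short and long screening operators. For $m\in\Z$, let $V^m$ be the common kernel of the short ones in $\bigoplus_{\lambda\in m\varpi_1+Q}\pi_{-p\lambda}$. By definition
\[
V=V^0=\W(p)_{A_r}.
\]

Sugimoto \cite{su21}, \cite{su23} proved the following for our range of $p$. The algebra $V$ is simple, and every $V^m$ is an irreducible $V$-module. The group $G=SL_n(\C)$ acts on $V$ by automorphisms, and $\W=V^G$ is the universal principal $\W$-algebra of $\mathfrak{sl}_n$ at level $p-n$. Moreover
\be\label{dec}
V^m=\bigoplus_{\lambda\in P_+\cap(m\varpi_1+Q)}L(\lambda)\otimes T_\lambda,\qquad T_\lambda=\W\,e^{-p\lambda},
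\ee
where the $T_\lambda$ are pairwise inequivalent irreducible $\W$-modules. The long screening operators act as the lowering operators of $\mathfrak{sl}_n$, and $V^m\cap\pi_{-p\lambda}$ is the weight space of weight $\lambda$. By (\ref{weight}), $V$ is of CFT type with $V_{(1)}=0$, so it is self-contragredient.

We also need standard facts on Drinfeld--Sokolov reduction \cite{fb}, \cite{af}. One has $A(\W)=\C[\h^*]^{\Sn}$, and $e^\mu$ is a highest weight vector of highest weight $\gamma=\mu-(p-1)\rho$, taken modulo $\Sn$. By Feigin--Frenkel duality, the Weyl modules of highest weight $\lambda$ at the two shifted levels $\kappa=p$ and $\kappa=1/p$ both reduce to $\W$-modules $D^\kappa_\lambda$. Such a module has a Poincar\'e--Birkhoff--Witt basis over a copy of $L(\lambda)$ with its principal grading. Also $T_\lambda\cong D^{1/p}_\lambda$ \cite{su23}. Consequently
\be\label{rank}
\rk T_\lambda=\dim L(\lambda),\ \text{ and }\ T_\lambda/C_1(T_\lambda)\text{ lies in levels }0,\ldots,2(\lambda,\rho).
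\ee

The module $D=D^p_{\varpi_1}$ has $\rk D=n$. The Wakimoto realization maps it to $\pi_{\varpi_1}$, sending its lowest vector $u$ to $e^{\varpi_1}$. Project $\pi_{\varpi_1}$ onto $\C[\h^*]$ by discarding all oscillators of index $\leq-2$. This sends $C_1(D)$ into the ideal generated by the invariants of positive degree, and it sends $L_{-1}^ku$ to a nonzero multiple of $\gamma_1^k$. For $k<n$ these powers are independent modulo that ideal. So the $L_{-1}^ku$ span $D/C_1(D)$, the vector $u$ generates $D$, and
\be\label{rankX}
\rk \W e^{\varpi_1}\leq n.
\ee

\subsection*{Degenerate fusion}

Let $X=\W e^\mu$ with $\mu=\varpi_1$ or $\mu=-p\varpi_1$, and let $Z$ be a highest weight $\W$-module of highest weight $\gamma$. Consider a nonzero intertwining operator on $X\otimes Z$. Assume that $L_0$ is diagonalizable on its target, with eigenvalues in finitely many sets $h+\N$. The familiar fusion rule of a degenerate field takes the following form.

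\vspace{0.2cm}

\noindent(DF) \textit{The span of the coefficients contains a highest weight vector of highest weight $\gamma+w\mu$, for some $w\in\Sn$, whose conformal weight has minimal real part in that span.}

\vspace{0.2cm}

Indeed, an $L_0$-eigenspace of minimal real part is a quotient of $A(X)\otimes_{A(\W)}\C_\gamma$, where $A(X)$ is the Frenkel--Zhu bimodule \cite{fz}. Since $\rk X\leq n$, the right $A(\W)$-module $A(X)$ is generated by $n$ elements. For generic $\gamma$, apply the free field vertex operator of $X$ to the Fock modules with highest weights in $\Sn\gamma$. This gives $n$ inequivalent one-dimensional quotients of $A(X)\otimes\C_\gamma$, of highest weights $\gamma+\nu$ with $\nu\in\Sn\mu$. Hence $A(X)$ is free of rank $n$. Left multiplication by $f\in A(\W)$ has characteristic polynomial $\prod_\nu(t-f(\gamma+\nu))$ for generic $\gamma$, and therefore for all $\gamma$. So every joint eigenvalue of $A(\W)$ is evaluation at one of the points $\gamma+\nu$, which proves (DF).

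\section{Finiteness properties of the algebras}

\subsection*{Finite closure implies $\boldsymbol{C_2}$-cofiniteness}

Consider any simple $\W$-algebra with at most countably many irreducible $\N$-gradable modules, and let $A$ be its Zhu algebra. We use Amitsur's counting argument. If $a\in A$ and $a-t$ has no left inverse, then $t\in\C$ is an eigenvalue of $a$ on a simple $A$-module. There are countably many simple modules, each of countable dimension. So there are left inverses $b_t$ of $a-t$ for uncountably many $t$, and they satisfy a nontrivial finite relation $\sum_tc_tb_t=0$. Multiplying it on the right by $\prod_t(a-t)$ shows that $a$ is algebraic.

Every homogeneous element of positive degree in $\gr A$ is therefore nilpotent. As $\gr A$ is commutative and finitely generated, $A$ is finite-dimensional, and (iii) gives $C_2$-cofiniteness.

\subsection*{$\boldsymbol{C_2}$-cofiniteness of $\boldsymbol{\W(p)_{A_r}}$}

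To make (DF) available, we first place all $V^m$ in one vertex operator algebra. Choose $b\geq2$ with $b+pr/n\in2\Z$, and $\sigma\in\{0,\frac12\}$ with $\sigma\equiv(p-1)r/2\pmod\Z$. Take one more free boson and a momentum $\xi$ with $\xi^2=b$. Choose its conformal vector so that $e^{m\xi}$ has weight $bm^2/2-\sigma m$. Let $R^j$ be the sum of its Fock modules of momenta $m\xi$ with $m\equiv j\pmod n$. The lattice
\[
\{(-\sqrt p\,\lambda,m\xi)\,|\,m\in\Z,\ \lambda\in m\varpi_1+Q\}
\]
is even, and all conformal weights in its vertex algebra are integers. The kernel of the short screening operators is the subalgebra
\[
\tilde V=\bigoplus_{j\in\Z/n\Z}V^j\otimes R^j,
\]
which is of CFT type. It is simple, because its components are inequivalent irreducible $V\otimes R^0$-modules with nonzero products. We will show that $\tilde V$ is $C_2$-cofinite. By Miyamoto's theorem on cyclic orbifolds of simple algebras of CFT type \cite{mi15}, so is $V\otimes R^0$, and hence $V$.

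The first claim is that \textit{$R(\tilde V)$ is a finitely generated $R(\W)$-module.} The lattice modules $R^j$ are $C_2$-cofinite. So by (\ref{rank}), each summand $L(\lambda)\otimes T_\lambda\otimes R^j$ contributes a finitely generated module. We must show that almost all summands lie in $C_2(\tilde V)$. This space is stable under derivations, such as the long screening operators, and under all modes $a_{-1}$. It therefore suffices to treat $u\otimes v$, where $u\in T_\lambda$ has level at most $2(\lambda,\rho)$ and $v$ lies in a Fock module.

Write $\lambda=\sum_i\lambda_i\varpi_i=\lambda'+\lambda''$ with $\lambda''=\sum_in\lfloor\lambda_i/2n\rfloor\varpi_i\in Q$. Then
\[
e^{-p\lambda}\otimes v=\pm(e^{-p\lambda''})_{-1-p(\lambda',\lambda'')}\,(e^{-p\lambda'}\otimes v)\in F^{p(\lambda',\lambda'')}\tilde V.
\]
The vector $u$ is a linear combination of words of length at most $2(\lambda,\rho)$ in weight-raising modes of the generators of $\W$, applied to $e^{-p\lambda}$. These generators have weight at most $n$, so by (\ref{li}) each letter lowers the filtration index by at most $n$. Thus $u\otimes v$ has filtration index at least $p(\lambda',\lambda'')-2n(\lambda,\rho)$. The first term grows quadratically in $\lambda$, so the index is positive for almost all $\lambda$, and the claim follows.

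In particular $\tilde V$ is a $\W$-algebra, and $A(\tilde V)$ is a finitely generated right $A(\W)$-module. The second claim is that \textit{every $\gamma$ in its support has rational coordinates.} The support is then a countable closed subset of $\h^*/\Sn$, hence finite. So $A(\tilde V)$ is finite-dimensional, and (iii) completes the proof.

Let $\gamma$ lie in the support. A simple quotient of $A(\tilde V)\otimes_{A(\W)}\C_\gamma$ is the top level of an irreducible $\tilde V$-module $Y$. This top level contains a highest weight vector $y$ for $\W$ of highest weight $\gamma$. Let $\Omega\ni y$ be the space of vectors of $Y$ killed by the positive modes of the extra boson. Decomposing $Y$ over the lattice algebra $R^0$ shows that the operator $L_0$ of $\W$ is diagonalizable on $\Omega$. Its eigenvalues lie in finitely many sets $h+\N$, and any two differ by a rational number.

Put $\Gamma=L(\varpi_1)\otimes T_{\varpi_1}\otimes R^1$. Removing the free boson factors from the fields of $\Gamma$ leaves a family of $\W$-intertwining operators from $T_{\varpi_1}\otimes\Omega$ to $\Omega$. Let $Z_0=\W y$, and let $Z_{k+1}$ be the span of their coefficients on $Z_k$. Then
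\be\label{return}
y\in Z_{nk}\qquad\text{for all }k\in\N.
\ee
To see this, antisymmetrize $Y(a^1,x_1)\cdots Y(a^n,x_n)\mathbf 1$ over a basis $a^1,\ldots,a^n$ of the space $L(\varpi_1)\otimes e^{-p\varpi_1}\otimes e^\xi$. The result is nonzero, since simple vertex operator algebras are nondegenerate \cite{li03}. Its coefficients have $\mathfrak{sl}_n$-weight zero and are killed by the long screening operators, so they lie in $\W\otimes R^0$. The span of the $n$-fold products of elements of $\Gamma$ thus meets this simple algebra in a nonzero ideal. It therefore contains $\mathbf 1$, which gives (\ref{return}).

Now suppose that $\gamma$ has a coordinate $t\notin\Q$. Let $\Sigma_k$ be the set of elements of $\Sn\gamma+\Q P$ that have $t+kp/n$ among their coordinates. We show by induction that every nonzero quotient of $Z_k$ contains a highest weight vector with highest weight in $\Sigma_k$. This is clear for $k=0$.

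Let $\bar Z$ be a nonzero quotient of $Z_{k+1}$. The vectors of $Z_k$ on which all induced intertwining operators into $\bar Z$ vanish form a proper submodule. The quotient by it contains a highest weight vector of some highest weight $\gamma'\in\Sigma_k$. By (DF), $\bar Z$ contains one of highest weight $\gamma'-p\varepsilon_i$ for some $i$. The difference
\[
h(\gamma'-p\varepsilon_i)-h(\gamma')=-\gamma'_i+\frac{pr}{2n}
\]
is rational, so $\gamma_i'\neq t+kp/n$. Subtracting $p\varepsilon_i$ increases every other coordinate by $p/n$. Hence $\gamma'-p\varepsilon_i\in\Sigma_{k+1}$, as required.

It follows that all conformal weights of $Z_k$ have real part at least $\inf\operatorname{Re}h(\Sigma_k)$, since the quotient by the largest submodule with this property must vanish. On $\Sigma_k$ the imaginary parts of the coordinates are fixed, while one real part tends to infinity with $k$. So this bound tends to infinity, contradicting (\ref{return}). This proves the second claim.

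From now on, $\cC$ is the module category of $V$. By (i) and (ii), it is a finite braided tensor category.

\subsection*{Gradings and Weyl symmetry}

Give $V\cap\pi_{-p\lambda}$ the degree $\lambda$. A \textit{graded} module is an object of $\cC$ with a compatible grading by $\Q P$. We write $N\langle s\rangle$ for $N$ with all degrees increased by $s$.

Contragredients of graded modules are graded. So are fusion products: the characters of $\Q P$ act on them by the universal property, and they are spanned by eigenvectors, namely the coefficients of the canonical intertwining operator on homogeneous vectors. The spaces of homomorphisms are finite-dimensional and graded. As for graded Artin algebras \cite{gg}, every graded module is thus a sum of graded modules that are indecomposable in $\cC$, and the grading of such a module is unique up to a shift and isomorphism. Socles are graded, so there are also graded composition series.

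Call a graded indecomposable module \textit{normalized} if the mean degree on its lowest weight space is zero. Modules can be twisted by elements of $G$. Twisting a graded module by a representative of $w\in\Sn$ gives a graded module, with degrees transformed by $w$. Call a graded module \textit{symmetric} if it is isomorphic to all its $G$-twists, and isomorphic as a graded module to all its Weyl twists. Fusion products of symmetric modules are symmetric.

The group $G$ has no proper subgroup of finite index. It therefore fixes the class of every irreducible module, and of every indecomposable summand of a symmetric module. Since Weyl twists preserve normalization, all these modules are symmetric once they are normalized. The Krull--Schmidt and Jordan--H\"older theorems now give:

\vspace{0.2cm}

\noindent(WS) \textit{Let $Y$ be symmetric and let $N$ be normalized. If $N\langle s\rangle$ is an indecomposable summand of $Y$, so is $N\langle ws\rangle$ for every $w\in\Sn$. The same holds for composition factors.}

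\subsection*{The fundamental module}

The module responsible for the failure of finite closure is
\[
M=V\,e^{\varpi_1}\subset\bigoplus_{\lambda\in Q}\pi_{\varpi_1-p\lambda},
\]
graded so that $e^{\varpi_1}$ has degree zero. Put $X=\W e^{\varpi_1}$.

First, \textit{the lowest weight space of $M$ is $\C e^{\varpi_1}$.} Indeed, $M$ is spanned by the coefficients of intertwining operators on $T_\lambda\otimes X$ with $\lambda\in P_+\cap Q$, and $\lambda=0$ contributes $X$. For $\lambda\neq0$, skew-symmetry and (DF) show that the lowest weight of the contribution is $h(\varepsilon_i-p\lambda-(p-1)\rho)$ for some $i$. This exceeds the weight of $e^{\varpi_1}$, because $(p-1)\rho-\varpi_1$ is dominant and so
\[
|p\lambda+(p-1)\rho-\varepsilon_i|\geq|p\lambda+(p-1)\rho-\varpi_1|>|(p-1)\rho-\varpi_1|.
\]

Second, we have
\be\label{dM}
d(M)\leq n.
\ee
Let $X^{(1)}=X$, and let $X^{(k)}\subset M^{\boxtimes k}$ be spanned by the coefficients of the canonical intertwining operator on $X\otimes X^{(k-1)}$. This $\W$-module generates $M^{\boxtimes k}$ over $V$. By (\ref{nahm}) and (\ref{rankX}), $\rk X^{(k)}\leq n^k$. With $m_\lambda=\dim\Hom_\W(X^{(k)},T_\lambda)$, it maps onto every finite sum $\bigoplus_\lambda T_\lambda^{\oplus m_\lambda}$. Thus (\ref{dec}) and (\ref{rank}) give
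\[
\dim\Hom_V(M^{\boxtimes k},V)\leq\sum_{\lambda\in P_+\cap Q} m_\lambda\dim L(\lambda)=\sum_{\lambda\in P_+\cap Q} m_\lambda\rk T_\lambda\leq n^k,
\]
and (\ref{growth}) yields (\ref{dM}).

Third, we prove by induction on $r$ that \textit{$M$ is irreducible and $d(M)=n$.} For $r=1$ we use the known structure of $\W(p)$ \cite{am08}, \cite{tw}. This algebra is not a direct summand of its lattice algebra. It has irreducible modules $X_s=\W(p)\,e^{(s-1)\varpi_1}$ of dimension $d(X_s)=s$ for $1\leq s\leq p$. The module $X_p$ is projective, and with $X_0=0$,
\be\label{triplet}
X_2\boxtimes X_s\cong X_{s-1}\oplus X_{s+1}\qquad(1\leq s<p).
\ee
Here $M=X_2$, so the assertion holds.

Let $r\geq2$, and mark by a bar the objects of rank $r-1$ built from $\alpha_1,\ldots,\alpha_{r-1}$. Let $B\supset V$ be the kernel of the first $r-1$ short screening operators in $\bigoplus_{\lambda\in Q}\pi_{-p\lambda}$. Split the momenta into their components along $\varpi_r$ and orthogonal to it. This gives
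\[
B=\bigoplus_{j\in\Z/r\Z}\bar V^j\otimes K^j,
\]
where $K^0$ is a lattice algebra of rank one and the $K^j$ are inequivalent irreducible $K^0$-modules. As for $\tilde V$, the algebra $B$ is simple. It is therefore a simple current extension of $B^0=\bar V\otimes K^0$ \cite{mc20}. Induction from $B^0$ to $B$ is an exact tensor functor and preserves projectivity \cite{ckm}. It also preserves irreducibility, since the currents act freely on the lattice cosets.

The $B$-module $E=B\,e^{\varpi_1}$ is induced from the product of $\bar M$ with an irreducible lattice module. By the induction hypothesis, $E$ is irreducible. Its fusion powers have the same lengths as those of $\bar M$, so $d(E)=r$. Likewise $B\,e^{\varpi_r}$ is induced from the product of $\bar V$ with a lattice module, so it is invertible. Grade both modules by giving the generating exponential degree zero, and let $J$ be the graded inverse of $B\,e^{\varpi_r}$.

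The algebra $B$ contains the current $H$ whose zero mode acts on $\pi_\mu$ by $(\mu,\varpi_r)$. On a graded $B$-module, the operator
\[
\delta=H_0+p\,(\deg,\varpi_r)
\]
commutes with $B$. If it is a scalar on $Y$, we call this scalar $\delta(Y)$. It is additive under fusion, and
\be\label{delta}
\delta(Y\langle s\rangle)=\delta(Y)+p(s,\varpi_r),\qquad\delta(E)=\frac1n,\qquad\delta(J)=-\frac rn.
\ee

Suppose that $M$ has a proper graded irreducible submodule $M_0$. The inclusion $M_0\subset E$ gives a surjection $F(M_0)\to E$, while $d(M_0)\leq d(M)-1\leq r$ by (\ref{dM}). Hence $F(M_0)\cong E$. Let $N=M_0\langle s_0\rangle$ be normalized. Its degrees form an $\Sn$-stable subset of $s_0+Q$, which forces $s_0\in P$. So $\delta_0=\delta(F(N))$ satisfies $n\delta_0\in1+p\Z$, and in particular $\delta_0\neq0$.

Let $S\langle s\rangle$ be a composition factor of $N^{\boxtimes k}$, with $S$ normalized. By (WS) and the exactness of $F$,
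\[
\delta(F(S))+p(ws,\varpi_r)=k\delta_0\qquad\text{for all }w\in\Sn.
\]
Averaging over $w$ gives $\delta(F(S))=k\delta_0$. As $k$ varies, this produces infinitely many irreducible modules, which is impossible. Thus $M$ is irreducible.

By the diagram automorphism, $M^-=V\,e^{\varpi_r}$ is irreducible too, with lowest weight space $\C e^{\varpi_r}$. We claim that it is the contragredient $M^*$. An irreducible module with one-dimensional lowest weight space is determined by a character of $A(V)$. This character is $G$-invariant, so it is determined by its restriction to $\W=V^G$. The contragredient of $\pi_\mu$ is $\pi_{2(p-1)\rho-\mu}$. So the restrictions for $M^*$ and $M^-$ are given by $(p-1)\rho-\varpi_1$ and $\varpi_r-(p-1)\rho$. These are conjugate under the longest element of $\Sn$, which proves the claim. The isomorphism is graded because both modules are normalized.

We now have surjections $F(M)\to E$ and $F(M^*)\to B\,e^{\varpi_r}$. The dual of the second is an injection $J\to F(M)$. The irreducible objects $J$ and $E$ are inequivalent, and their dimensions add up to $n$. By (\ref{dM}), we conclude that $d(M)=n$ and that
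\be\label{seq}
0\longrightarrow J\longrightarrow F(M)\longrightarrow E\longrightarrow0
\ee
is an exact sequence of graded objects of $\cC_B$. This finishes the induction.

The operator $\delta$ lets us pass from (\ref{seq}) to a direct sum. Consider graded objects $Y$ of $\cC_B$ with a finite increasing filtration by graded subobjects $Y_{\leq t}$, $t\in\Q$, such that $Y_{\leq t}/Y_{<t}$ is a $B$-module on which $\delta=t$. Such a filtration is unique, since $Y_{\leq t}$ is the largest graded subobject whose composition factors all have $\delta\leq t$. It is therefore inherited by graded direct summands. The associated graded module $\gr Y$ is compatible with direct sums and shifts, and also with tensor products, since these are exact. As $\delta(J)<\delta(E)$, the sequence (\ref{seq}) is a filtration of this kind. Hence $\gr F(N)$ is defined for every graded summand $N$ of $M^{\boxtimes k}$, and
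\be\label{gr}
\gr F(M^{\boxtimes k})\cong(J\oplus E)^{\boxtimes k},
\ee
with fusion over $B$ on the right.

\subsection*{The algebras of rank two}

Let $r=2$, so that $\bar V=\W(p)$. For a graded indecomposable $B$-module $Y$, let $\eta(Y)$ be the mean of $(\deg,\alpha_1)$ on its lowest weight space. Thus $\eta(Y\langle s\rangle)=\eta(Y)+(s,\alpha_1)$. We first show that
\be\label{eta}
\eta(Y)=0\ \text{ for every nonprojective graded indecomposable summand $Y$ of }(J\oplus E)^{\boxtimes k}.
\ee

The module $J^{\boxtimes(k-l)}\boxtimes E^{\boxtimes l}$ is induced from the product of $X_2^{\boxtimes l}$ with a lattice module. The function $(\deg,\alpha_1)$ on it comes from the normalized rank one gradings of $X_2$, $\bar V$ and $\bar V^1$. The right-hand side of (\ref{triplet}) is multiplicity free. So (WS), applied in rank one, shows that (\ref{triplet}) holds for the normalized gradings without any shifts. Consequently $X_2^{\boxtimes l}$ is a sum of a projective module and of normalized modules $X_s$ with $s<p$.

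The projective part induces a projective $B$-module. Each $X_s$ induces an irreducible one, which over $\bar V$ consists of copies of $X_s$ and $\bar V^1\boxtimes X_s$. These two modules are symmetric, so the mean degree vanishes on each of their weight spaces. This proves (\ref{eta}).

The summand $J^{\boxtimes k}$ is not projective. Otherwise, being invertible, it would make all $B$-modules projective. Then $B$ would be a direct summand of the lattice algebra, and the same would hold for $\W(p)$.

Now assume that only finitely many indecomposable modules $N_1,\ldots,N_q$ occur as summands of the $M^{\boxtimes k}$, and normalize them. Fix $k$. By (\ref{gr}) and the Krull--Schmidt theorem, there are a summand $N_j\langle s\rangle$ of $M^{\boxtimes k}$ and a graded indecomposable summand $Y$ of $\gr F(N_j)$ with
\[
Y\langle s\rangle\cong J^{\boxtimes k}.
\]
The module $M$ is irreducible and normalized, so $M^{\boxtimes k}$ is symmetric. By (WS), every $N_j\langle ws\rangle$ is a summand of $M^{\boxtimes k}$. Hence every $Y\langle ws\rangle$ is a nonprojective summand of $(J\oplus E)^{\boxtimes k}$, and (\ref{eta}) gives
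\[
\eta(Y)+(ws,\alpha_1)=0\qquad\text{for all }w\in\mathfrak S_3.
\]
Averaging shows that $\eta(Y)=0$. Then $s$ is orthogonal to all roots, so $s=0$. By (\ref{delta}),
\[
\delta(Y)=\delta(J^{\boxtimes k})=-\frac{2k}3.
\]
But $k$ is arbitrary, and the finitely many modules $\gr F(N_j)$ have only finitely many indecomposable summands. This contradiction shows that the fusion powers of $M$ contain infinitely many inequivalent indecomposable summands.

\subsection*{The algebras of arbitrary rank}

Let $r\geq3$, and suppose that the last statement is known for $\bar M$. If the powers of $M$ had only finitely many indecomposable summands up to isomorphism, then by (\ref{gr}) so would the $B$-modules $E^{\boxtimes k}$. The same would hold for their restrictions to $B^0=\bar V\otimes K^0$. However, the restriction of $E^{\boxtimes k}$ has as a direct summand the product of $\bar M^{\boxtimes k}$ with an irreducible $K^0$-module. This contradicts the hypothesis on $\bar M$, so the statement holds for all $r\geq2$.

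A set of indecomposable modules that contains $M$ and closes under fusion must contain all these summands. Altogether, the following has been proved.

\vspace{0.2cm}

\noindent\textit{Theorem}. For all integers $p\geq r\geq2$, the simple self-contragredient $\W$-algebra $V=\W(p)_{A_r}$ is $C_2$-cofinite, and the fusion powers of its irreducible module $V e^{\varpi_1}$ have infinitely many inequivalent indecomposable direct summands. Thus $C_2$-cofiniteness does not imply finite closure under fusion. Conversely, every simple $\W$-algebra with finite closure is $C_2$-cofinite.

\begin{thebibliography}{99}\small

\bibitem{am08} D.~Adamovi\'c and A.~Milas, \textit{On the triplet vertex algebra $\W(p)$}, Adv. Math. 217 (2008).
\bibitem{am12} D.~Adamovi\'c and A.~Milas, \textit{$C_2$-cofinite $\W$-algebras and their logarithmic representations}, arXiv:1212.6771.
\bibitem{af} T.~Arakawa and E.~Frenkel, \textit{Quantum Langlands duality of representations of $\W$-algebras}, Compos. Math. 155 (2019).
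\bibitem{cf} N.~Carqueville and M.~Flohr, \textit{Nonmeromorphic operator product expansion and $C_2$-cofiniteness for a family of $\W$-algebras}, J. Phys. A 39 (2006).
\bibitem{cst} K.~Coulembier, M.~Stroi\'nski and D.~Tubbenhauer, \textit{Simple algebras and exact module categories}, preprint (2025).
\bibitem{ckm} T.~Creutzig, S.~Kanade and R.~McRae, \textit{Tensor categories for vertex operator superalgebra extensions}, Mem. Amer. Math. Soc. 295 (2024).
\bibitem{clr} T.~Creutzig, S.~Lentner and M.~Rupert, \textit{An algebraic theory for logarithmic Kazhdan--Lusztig correspondences}, preprint (2023).
\bibitem{cmsy} T.~Creutzig, R.~McRae, K.~Shimizu and H.~Yadav, \textit{Commutative algebras in Grothendieck--Verdier categories, rigidity, and vertex operator algebras}, arXiv:2409.14618.
\bibitem{dgrz} C.~Dong, X.~Gao, L.~Ren and Y.~Zhu, \textit{Zhu's algebra and $C_2$-cofiniteness of vertex operator algebras}, arXiv:2612.50767.
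\bibitem{egno} P.~Etingof, S.~Gelaki, D.~Nikshych and V.~Ostrik, \textit{Tensor Categories}, AMS, 2015.
\bibitem{ft} B.~Feigin and I.~Tipunin, \textit{Logarithmic CFTs connected with simple Lie algebras}, arXiv:1002.5047.
\bibitem{fb} E.~Frenkel and D.~Ben-Zvi, \textit{Vertex Algebras and Algebraic Curves}, second edition, AMS, 2004.
\bibitem{fz} I.~Frenkel and Y.~Zhu, \textit{Vertex operator algebras associated to representations of affine and Virasoro algebras}, Duke Math. J. 66 (1992).
\bibitem{gk} M.~Gaberdiel and H.~Kausch, \textit{A rational logarithmic conformal field theory}, Phys. Lett. B 386 (1996).
\bibitem{gg} R.~Gordon and E.~Green, \textit{Graded Artin algebras}, J. Algebra 76 (1982).
\bibitem{hu} Y.-Z.~Huang, \textit{Cofiniteness conditions, projective covers and the logarithmic tensor product theory}, J. Pure Appl. Algebra 213 (2009).
\bibitem{hkl} Y.-Z.~Huang, A.~Kirillov and J.~Lepowsky, \textit{Braided tensor categories and extensions of vertex operator algebras}, Comm. Math. Phys. 337 (2015).
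\bibitem{hlz} Y.-Z.~Huang, J.~Lepowsky and L.~Zhang, \textit{Logarithmic tensor category theory}, I--VIII, preprints (2010--2011).
\bibitem{li03} H.~Li, \textit{Simple vertex operator algebras are nondegenerate}, J. Algebra 267 (2003).
\bibitem{li05} H.~Li, \textit{Abelianizing vertex algebras}, Comm. Math. Phys. 259 (2005).
\bibitem{mc20} R.~McRae, \textit{On the tensor structure of modules for compact orbifold vertex operator algebras}, Math. Z. 296 (2020).
\bibitem{mc} R.~McRae, \textit{Rigidity for pivotal braided r-categories of moderate growth and applications to vertex operator algebras}, arXiv:2611.17732.
\bibitem{ms} R.~McRae and V.~Sopin, \textit{Fusion and (non)-rigidity of Virasoro Kac modules in logarithmic minimal models at $(p,q)$-central charge}, Phys. Scr. 99 (2024).
\bibitem{mi14} M.~Miyamoto, \textit{$C_1$-cofiniteness and fusion products of vertex operator algebras}, in: Conformal Field Theories and Tensor Categories, Springer, 2014.
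\bibitem{mi15} M.~Miyamoto, \textit{$C_2$-cofiniteness of cyclic-orbifold models}, Comm. Math. Phys. 335 (2015).
\bibitem{na} W.~Nahm, \textit{Quasi-rational fusion products}, Int. J. Mod. Phys. B 8 (1994).
\bibitem{os} V.~Ostrik, \textit{Tensor ideals in the category of tilting modules}, Transform. Groups 2 (1997).
\bibitem{su21} S.~Sugimoto, \textit{On the Feigin--Tipunin conjecture}, Selecta Math. 27 (2021).
\bibitem{su23} S.~Sugimoto, \textit{Simplicity of higher rank triplet $W$-algebras}, Int. Math. Res. Not. (2023).
\bibitem{tw} A.~Tsuchiya and S.~Wood, \textit{The tensor structure on the representation category of the $\W_p$ triplet algebra}, J. Phys. A 46 (2013).
\bibitem{zhu} Y.~Zhu, \textit{Modular invariance of characters of vertex operator algebras}, J. Amer. Math. Soc. 9 (1996).

\end{thebibliography}

\end{document}
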